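# Formal, smooth and holomorphic equivalence of CR manifolds: a sharp trichotomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kossovskiy and Lamel found real-analytic CR manifolds that are $C^\infty$ CR-equivalent but not biholomorphic. We show that the possible failure is governed by the codimension $d$ of the CR orbit. For $d\ge2$, one smooth class can contain an infinite-dimensional family of germs that are pairwise inequivalent in a prescribed Denjoy–Carleman class, and formal equivalence need not imply smooth equivalence. For $d=1$, analyticity can fail even at strongly pseudoconvex points, but formal equivalence always implies Gevrey equivalence. In particular, formally equivalent real-analytic hypersurfaces of $\mathbb C^N$ are smoothly CR-equivalent for every $N$.

## 1. Introduction

We consider germs at $0$ of generic real-analytic submanifolds $M\subset\mathbb C^N$ of *type* $(n,k)$, meaning CR dimension $n\geq1$ and codimension $k\ge1$, with $N=n+k$. A *formal equivalence* is an invertible formal holomorphic map sending one germ into another. The Taylor series of a smooth CR diffeomorphism is a formal equivalence. A map $h$ is *Gevrey* if $|\partial^\alpha h|\le C^{|\alpha|+1}|\alpha|!^{\sigma}$ for some $C,\sigma$. For background see [BER].

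### Previous results

- Formal equivalence implies holomorphic equivalence at points in general position [BRZ] and at minimal points [BMR]. At a minimal point, formal equivalences can be approximated to any order by holomorphic ones, and they converge if the germs are holomorphically nondegenerate [BMR].
- For every type $(n,k)$, Kossovskiy and Shafikov [KS] found holomorphically nondegenerate germs that are formally but not holomorphically equivalent.
- Kossovskiy and Lamel [KL] found such germs that are even $C^\infty$ CR-equivalent. The Levi form of their examples vanishes at $0$. For $k\ge2$ the examples are products of a hypersurface with $\mathbb R^{k-1}$, so they are nowhere minimal.
- Kossovskiy, Lamel and Stolovitch [KLS] asked whether formally equivalent real-analytic hypersurfaces in $\mathbb C^N$ are smoothly CR-equivalent. They proved this for $N=2$, with Gevrey regularity, and deduced Mir's conjecture that formal equivalences of Levi-nonflat real-algebraic hypersurfaces in $\mathbb C^2$ converge.
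- Formal equivalences of $1$-nonminimal hypersurfaces in $\mathbb C^2$ converge, by Juhlin and Lamel [JL].

### Two invariants

Let $\bar L_1,\dots,\bar L_n$ be a basis of the CR vector fields on $M$. Let $\mathfrak g_\nu$ be the module, over complex-valued analytic germs, generated by the brackets of length at most $\nu$ of the $L_j,\bar L_j$. Put $\mathfrak g=\bigcup_\nu\mathfrak g_\nu$. The *orbit codimension* is
$$d=\dim M-\dim\mathfrak g(0)\in\{0,\dots,k\}.$$
Minimality means $d=0$.

If $d=1$, there are real-analytic coordinates $(p,t)\in\mathbb R^{2n+k-1}\times\mathbb R$ on $M$ in which
$$\mathfrak g\ \text{ is generated by the }\partial_{p_i}\text{ and }t^m\partial_t,\qquad 1\le m\le\infty,\quad t^\infty:=0. \tag{1}$$
Indeed, straighten a nonvanishing real field of $\mathfrak g$ to $\partial_{p_1}$. Let $Y$ be a column of real generators for the fields in $\mathfrak g$ with no $\partial_{p_1}$-component. Then $\partial_{p_1}Y=CY$ for an analytic matrix $C$, so $Y$ is an invertible matrix times $Y|_{p_1=0}$. Now repeat on $\{p_1=0\}$.

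We call $m$ the *order* of $M$. For hypersurfaces it is the usual nonminimality order, and $m=\infty$ means Levi-flat.

### New results

**Theorem A.** *Let $n\ge1$ and $1\le d\le k$. The following examples exist among holomorphically nondegenerate germs of type $(n,k)$ and orbit codimension $d$. When $d<k$ they are strongly pseudoconvex at $0$, that is, some scalar Levi form is positive definite.*

1. *For $d=1$ and each $2\le m<\infty$: a family of germs of order $m$, indexed by $(0,\infty)^{m-1}$, that are pairwise $C^\infty$ CR-equivalent and pairwise holomorphically inequivalent. They are minimal outside a real hypersurface.*

2. *For $d\ge2$ and any positive sequence $(\omega_j)$: a family of pairwise $C^\infty$ CR-equivalent germs, indexed by $[0,1]^{\mathbb N}$, such that every formal equivalence $\sum H_\alpha Z^\alpha$ between distinct members satisfies*
$$\sup_{\alpha\ne0}\big(|H_\alpha|/\omega_{|\alpha|}\big)^{1/|\alpha|}=\infty .$$

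3. *For $d\ge2$: two germs that are formally equivalent, and $C^r$ CR-equivalent for every finite $r$, but not $C^\infty$ CR-equivalent.*

Part 1 contains the main theorem of [KL] for every $(n,k)$. For $k\geq 2$, part 2 replaces analyticity in that theorem by an arbitrary growth condition. For example, $\omega_j=e^{j^2}$ excludes all Gevrey equivalences. The next theorem shows that the hypothesis $d\ge2$ in parts 2 and 3 is necessary.

**Theorem B.** *Let $M$ have orbit codimension $1$ and order $m$, and let $H:M\to M^*$ be a formal equivalence. For every $\ell\geq1$ there is a Gevrey CR diffeomorphism $h:M\to M^*$ whose Taylor series agrees with $H$ up to order $\ell$. Moreover:*

- *if $m=1$ or $m=\infty$, then $h$ can be taken biholomorphic;*
- *if the germs are holomorphically nondegenerate and $m<\infty$, then $h$ can be taken with Taylor series exactly $H$, and for $m=1$ the series $H$ converges.*

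**Corollary C.** *Let $M,M^*\subset\mathbb C^N$, $N\ge2$, be germs of real-analytic hypersurfaces.*

1. *They are formally equivalent if and only if they are $C^\infty$ CR-equivalent, if and only if they are Gevrey CR-equivalent.*
2. *Suppose they are holomorphically nondegenerate. Then every formal equivalence is the Taylor series of a Gevrey CR diffeomorphism. It converges if $M$ is $1$-nonminimal, or if both hypersurfaces are real-algebraic.*

This answers the question of [KLS], and proves the analogue of Mir's conjecture, in all dimensions. The table shows which implications between notions of equivalence hold in general. Its first row is [BMR].

| | formal ⇒ smooth | smooth ⇒ Gevrey | smooth ⇒ holomorphic |
|---|---|---|---|
| $d=0$ | yes | yes | yes |
| $d=1$, $m\in\{1,\infty\}$ | yes | yes | yes |
| $d=1$, $2\le m<\infty$ | yes | yes | no |
| $d\ge2$ | no | no | no |

The link between nonminimal CR geometry and singular differential equations comes from [KS, KL, KLS]. The proof of Theorem B adapts the reflection method of [BMR] (see also [Me]), replacing convergent series by rings of the kind introduced by Denef and Lipshitz [DL]. The notation of Section 2 is independent of that of Sections 3 and 4.

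## 2. Proof of Theorem A

We build CR manifolds whose equivalence problem is a linear differential equation.

### 2.1. The construction

Use complex coordinates $(z,w,\tau)\in\mathbb C^n\times\mathbb C^{k-d}\times\mathbb C^d$ and real parameters $x,s\in\mathbb R^n$, $u\in\mathbb R^{k-d}$, $t\in\mathbb R^d$. Write $O(s^j)$ for an element of the ideal $(s_1,\dots,s_n)^j$. Put
$$q=|s|^2,\qquad l=k+2,\qquad \chi(q,t)=q+q^2+\sum_{j=1}^dt_jq^{j+2},\qquad \phi=\chi^l,$$
and $\psi=(q,q^2,\dots,q^{k-d})$.

Fix a real-analytic vector field $V\not\equiv0$ on $(\mathbb R^d,0)$ with $V(0)=0$. For an analytic germ $b:(\mathbb R^d,0)\to(\mathbb R^n,0)$ set
$$W_b=V+(x+b(t))\cdot\partial_x,$$
and extend this field holomorphically to $\mathbb C^N$. Define $M_b$ by the parametrization
$$(z,w,\tau)=\exp(i\phi W_b)(x+is,\ u+i\psi,\ t),$$
where the flow is taken at complex time $i\phi(s,t)$. Then $M_b$ is generic of type $(n,k)$, and $\Sigma=\{s=0\}$ is the real subspace $\mathbb R^N$. On $M_b$,
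$$z=x+is+i\phi\,(x+b)+O(s^{2l+1}),\quad w_a=u_a+iq^a,\quad \tau=t+i\phi V(t)+O(s^{4l}). \tag{2}$$

Let $J=(x+is,u+i\psi,t)$. A vector annihilates $z,w,\tau$ exactly when it annihilates $dJ+iW_b(J)\,d\phi$. Substitution therefore shows that a basis of CR fields is
$$\bar L_j=\partial_{s_j}-i\partial_{x_j}-i\sum_a\partial_{s_j}(q^a)\,\partial_{u_a}-\frac{i\,\phi_{s_j}}{1+iV\phi}\,(W_b+is\cdot\partial_x). \tag{3}$$

**Lemma 1.** *Suppose $(V-1)E=b'-b$ has a real solution $E(t)$ of class $C^r$, $1\le r\le\infty$, with $E(0)=0$. Then $M_b$ and $M_{b'}$ are $C^r$ CR-equivalent. A real formal solution with $E(0)=0$ gives a formal equivalence.*

*Proof.* The map $(x,s,u,t)\mapsto(x+E(t),s,u,t)$ sends $W_b$ to $W_{b'}$ and preserves every other ingredient of (3). In the formal case, $(z+E(\tau),w,\tau)$ conjugates the two flows, and hence sends $M_b$ to $M_{b'}$. ∎

### 2.2. Brackets

Let $\mathfrak h$ be the free module generated by the commuting fields $\partial_{s_j},\partial_{x_j},\partial_{u_a},V$. Let $\mathfrak k\subset\mathfrak h$ consist of the fields whose $V$-coefficient is $O(s)$.

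**Lemma 2.** *Near $0$ we have $\mathfrak g=\mathfrak h$ and $\mathfrak g_{2l-1}=\mathfrak k$. The germ $M_b$ has orbit codimension $d$ and is holomorphically nondegenerate. It is strongly pseudoconvex at $0$ if $d<k$.*

*Proof.* By (3), a bracket of length $\nu\le2l$ lies in $\mathfrak h$ and has $V$-coefficient $O(s^{2l-\nu})$. So $\mathfrak g_{2l-1}\subset\mathfrak k$.

Put $Y_{j,\nu}=\frac i2(\operatorname{ad}L_j)^{\nu-1}\bar L_j$. For $2\le\nu\le2l$, induction gives
$$Y_{j,\nu}=\sum_a\partial_{s_j}^\nu(q^a)\,\partial_{u_a}+\big(\partial_{s_j}^\nu(q^l)+O(s^{2l-\nu+1})\big)V+O(s^{2l-\nu})\cdot\partial_x .$$
Let $\mathfrak m$ be the maximal ideal at $0$. Modulo $\mathfrak m\mathfrak k$,
$$L_j,\bar L_j\equiv\partial_{s_j}\pm i\partial_{x_j},\qquad Y_{1,2a}\equiv(2a)!\,\partial_{u_a},\qquad Y_{j,2l-1}\equiv(2l)!\,s_jV .$$
Nakayama's lemma gives $\mathfrak g_{2l-1}=\mathfrak k$. The $V$-coefficient of $Y_{1,2l}$ is a unit, and $\mathfrak h$ is closed under brackets, so $\mathfrak g=\mathfrak h$. These equalities of finitely generated modules persist near $0$. Since $V(0)=0$, the orbit codimension is $d$.

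If $d<k$, the $u_1$-component of the Levi form at $0$ is a nonzero multiple of the identity. If $d=k$, then modulo the fields $L,\bar L$,
$$\tfrac i2[L_j,\bar L_h]\equiv\big(\partial_{s_j}\partial_{s_h}q^l+O(s^{2l-1})\big)V .$$
The Hessian of $q^l$ is at least $2l|s|^{2l-2}I$. So the Levi form is nondegenerate where $V\neq0$ and $s\ne0$ is small. In both cases holomorphic nondegeneracy follows. ∎

### 2.3. Rigidity

**Lemma 3.** *Let $H:(M_b,P)\to(M_{b'},P')$ be a formal equivalence, where $P\in\Sigma$ and $P,P'$ are near $0$. Then its $\tau$-component is $\tau$, and its $z$-component is $A(\tau)z+E(\tau)$, with real formal series $A,E$ satisfying*
$$A^TA=I,\qquad VA=0,\qquad (V-1)E=b'-Ab. \tag{4}$$

*Proof.* By Lemma 2, the annihilator of $\mathfrak g/\mathfrak g_{2l-1}$ is the ideal $(s)$. Formal equivalences preserve this annihilator. Hence $P'\in\Sigma$ and $H$ preserves $\mathbb R^N$, so $H$ has real coefficients. Primes will denote quantities at the image point. Note that $s'=O(s)$.

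*Triangular form.* Let $f(z,w,\tau)$ be a real series. By (2), $\operatorname{Im}f=f_x\cdot s+O(s^2)$ on $M_b$. If $f$ is independent of $z,w_1,\dots,w_{a-1}$, then $\operatorname{Im}f=q^af_{u_a}+O(s^{2a+1})$. Since $\operatorname{Im}w'=O(s^2)$ and $\operatorname{Im}\tau'=O(s^{2l})$, it follows that
$$H=\big(F(z,w,\tau),\,G(w,\tau),\,\gamma(\tau)\big).$$
Here $F_z$ and $\gamma$ are invertible, and $s'=F_xs+O(s^2)$.

*The $\tau$-equation.* The last formula in (2) gives $t'=\gamma(t)+O(s^{4l})$ and
$$\phi\;V\gamma=\phi'\;(V\circ\gamma)+O(s^{4l}).$$
The vector $V\circ\gamma$ is not the zero series. The terms of degree $2l$ in $s$ show that $|F_xs|^{2l}/q^l$ depends only on $t$. Hence
$$F_x^TF_x=c(t)I,\qquad V\gamma=c^l\,(V\circ\gamma)$$
for a unit $c(t)$.

Consequently $\chi'^{\,l}=(c\chi)^l+O(s^{4l})$. Both $\chi'$ and $c\chi$ equal $cq+O(s^3)$. Factoring the difference of $l$-th powers, whose cofactor has order exactly $2l-2$ in $s$, gives
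$$\chi(q',\gamma(t))=c\,\chi(q,t)+O(s^{2l+2}). \tag{5}$$
Thus $q'$ is a series in $(q,t)$ modulo $O(s^{2l+2})$. In particular,
$$q'\text{ has no terms of odd degree}\le2l+1\text{ in }s. \tag{6}$$

*The $z$-equation.* Differentiating $F_x^TF_x=c(t)I$ shows that $\langle F_{x_ix_j},F_{x_h}\rangle$ is skew in $j,h$. It is also symmetric in $i,j$, so it vanishes. Thus $F=A(w,\tau)z+E(w,\tau)$.

Suppose $F$ is independent of $w_1,\dots,w_{a-1}$, where $a\le k-d$. Then
$$s'=As+q^aF_{u_a}+O(s^{2a+1}).$$
The part of $q'$ of degree $2a+1$ is $2q^a\langle As,F_{u_a}\rangle$, so (6) gives $F_{u_a}=0$. By induction, $A$ and $E$ depend only on $\tau$.

Now (2) gives
$$s'=As+q^l\Delta+O(s^{2l+1}),\qquad \Delta=W_bF-c^l(F+b'\circ\gamma).$$
Again (6) forces $\Delta=0$, and so $q'=cq+O(s^{2l+2})$. Insert this in (5). The coefficient of $q^2$ gives $c=1$. Since $l\ge d+2$, the coefficients of $q^3,\dots,q^{d+2}$ give $\gamma(t)=t$. Then $A^TA=I$, and the equation $\Delta=0$ is the rest of (4). ∎

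### 2.4. Three choices of $V$

Let $\mathbf e$ be the first basis vector of $\mathbb R^n$.

**Part 1.** Take $d=1$ and
$$V=t^m\partial_t,\qquad b_\theta=\sum_{j=1}^{m-1}\theta_jt^j\,\mathbf e,\qquad\theta_j>0 .$$
By Lemma 2, $M_{b_\theta}$ has order $m$ and is minimal where $t\ne0$.

For any $b$, the equation $(V-1)E=b$ has the unique formal solution $E=-\sum_{\nu\ge0}V^\nu b$. By Lemma 7 below it has a real smooth solution with this Taylor series. Lemma 1 shows that all the germs are smoothly equivalent.

Suppose $M_{b_\theta}$ and $M_{b_{\theta'}}$ are biholomorphic. In (4), $A$ is then a constant orthogonal matrix, and the series
$$E=-\sum_{j=1}^{m-1}(\theta_j'\mathbf e-\theta_jA\mathbf e)\sum_{\nu\ge0}\ \prod_{i=0}^{\nu-1}\big(j+i(m-1)\big)\;t^{j+\nu(m-1)}$$
converges. The inner series diverge, and they involve disjoint sets of exponents. Hence $\theta'_j\mathbf e=\theta_jA\mathbf e$ for all $j$. Taking norms gives $\theta=\theta'$.

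**Part 2.** Consider the numbers $\varrho>0$ for which infinitely many pairs of positive integers $(p_j,r_j)$ satisfy
$$|p_j-\varrho r_j|<\frac1{\nu_j!\,\omega_{\nu_j}},\qquad \nu_j=p_j+r_j+1 .$$
They form a $G_\delta$ set containing the positive rationals. By Baire's theorem we can fix an irrational such $\varrho$. Choose $\iota:\mathbb N\to\mathbb N$ taking each value infinitely often. For $\theta\in[0,1]^{\mathbb N}$ put
$$V=t_1\partial_{t_1}-\varrho\,t_2\partial_{t_2},\qquad b_\theta=\sum_j\theta_{\iota(j)}\,t_1^{p_j+1}t_2^{r_j}\,\mathbf e .$$
The series converges in the unit polydisc. The operator $V-1$ multiplies its $j$-th monomial by $p_j-\varrho r_j\ne0$. So $(V-1)E=b_\theta$ has a formal solution in $t_1,t_2$ with $E(0)=0$.

A smooth solution comes from the standard argument in Sternberg's linearization theory. By Borel's theorem it suffices to solve $(V-1)E=R$ with $R$ flat at $0\in\mathbb R^2$ and compactly supported. Using a cutoff homogeneous of degree zero, write $R=R_1+R_2$ with $R_i$ smooth and flat along $\{t_i=0\}$. Set
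$$E=\int_{-\infty}^0e^{-\sigma}R_1(e^\sigma t_1,e^{-\varrho\sigma}t_2)\,d\sigma-\int_0^\infty e^{-\sigma}R_2(e^\sigma t_1,e^{-\varrho\sigma}t_2)\,d\sigma .$$
Every derivative of $R_i$ is $O(|t_i|^\nu)$ for every $\nu$, so the integrals converge with all derivatives. On each integrand $V-1$ acts as $d/d\sigma$. Hence $(V-1)E=R$ and $E(0)=0$. By Lemma 1, all $M_{b_\theta}$ are smoothly equivalent.

Now take a formal equivalence $M_{b_\theta}\to M_{b_{\theta'}}$. Since $VA=0$ and $\varrho$ is irrational, $A$ is independent of $t_1,t_2$. By (4), the coefficient of $t_1^{p_j+1}t_2^{r_j}$ in $E$ has norm
$$\frac{|\theta'_{\iota(j)}\mathbf e-\theta_{\iota(j)}A(0)\mathbf e|}{|p_j-\varrho r_j|}\ \ge\ |\theta'_{\iota(j)}-\theta_{\iota(j)}|\;\nu_j!\,\omega_{\nu_j}.$$
If $\theta\ne\theta'$, the first factor on the right equals a fixed positive number for infinitely many $j$. This proves part 2.

**Part 3.** Take $V=t_1t_2\partial_{t_1}$ and $b=\dfrac{t_1}{1-t_1}\mathbf e$. We compare $M_0$ and $M_b$.

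The series $E=\sum_{j\ge1}t_1^j(jt_2-1)^{-1}\mathbf e$ solves $(V-1)E=b$ formally. Next let $\tilde b(t_1)$ be smooth, compactly supported and equal to $b$ near $0$. Put
$$E=-\int_0^\infty e^{-\sigma}\,\tilde b(e^{\sigma t_2}t_1)\,d\sigma .$$
Derivatives of the integrand of order at most $r$ are bounded by $C(1+\sigma)^re^{(r|t_2|-1)\sigma}$. So $E$ is of class $C^r$ on $\{|t_2|<1/r\}$, and there $(V-1)E=\tilde b$. Lemma 1 gives formal equivalence, and $C^r$ equivalence for every finite $r$.

Suppose there is a $C^\infty$ CR diffeomorphism $M_0\to M_b$. For large $j$, apply Lemma 3 to its Taylor series at the point
$$x=s=u=0,\qquad t=(0,1/j,0,\dots,0).$$
We get a formal solution of $(V-1)E=b$ centred at this point. Its coefficient $E_j$ of $t_1^j$ satisfies $(jt_2-1)E_j=\mathbf e$, which is impossible at $t_2=1/j$. This completes the proof of Theorem A. ∎

## 3. Rings of series in one variable

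### 3.1. Approximation

From now on $t$ is a single variable and $K=\mathbb C[[t]]$. For a finite tuple $b$ of elements of $tK$, put
$$\langle b\rangle=\{g(t,b(t)):g\in\mathbb C\{t,y\}\}.$$

For a tuple $c$ in $K$, define its *tail* $c^{[\nu]}$ by $c=P+t^\nu c^{[\nu]}$, where $P$ is the Taylor polynomial of degree at most $\nu$. Then $c^{[\nu]}=t(\mathrm{const}+c^{[\nu+1]})$. So the algebras $\langle c^{[\nu]}\rangle$ increase with $\nu$, and
$$a\in\langle b\rangle,\ a(0)=0\quad\Longrightarrow\quad a/t\in\langle b^{[1]}\rangle. \tag{7}$$

Call a subring $D\subset K$ *admissible* if $D\cap tK=tD$ and $\langle b\rangle\subset D$ for all tuples $b$ in $tD$. Such a ring is a discrete valuation ring with completion $K$. Examples are $K$ itself and, by (7), $\bigcup_\nu\langle c^{[\nu]}\rangle$.

For variables $x=(x_1,\dots,x_r)$ define
$$D\{x\}=\{\Psi(x,t,b(t)):\ \Psi\text{ convergent},\ b\text{ a finite tuple in }tD\}\subset\mathbb C[[t,x]].$$

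These rings form a Weierstrass system over $D$ in the sense of Denef and Lipshitz ([DL]; see [R, Definition 2.19]). The axioms are checked as follows.

- The rings contain $D[x]$, are invariant under permutations of the variables, and satisfy $D\{x,x'\}\cap K[[x]]=D\{x\}$.
- An element with nonzero constant term is invertible, since $1/\Psi$ converges.
- An element divisible by $t$ in $K[[x]]$ is divisible by $t$ in $D\{x\}$. Substitute $b=t(\mathrm{const}+b^{[1]})$, as in (7).
- Weierstrass division by an $x_r$-regular element holds in $D\{x\}$. Divide the convergent representatives, treating $t$ and the arguments occupied by $b$ as parameters.

The approximation theorem for Weierstrass systems over a discrete valuation ring [DL, Theorem 1.1] therefore gives the following.

**Approximation theorem.** *Let $D$ be admissible and let $F$ be a finite tuple in $D\{x,y\}$. Suppose $F(x,\hat y)=0$ for a tuple $\hat y$ in $\mathbb C[[t,x]]$ without constant terms. Then there are solutions in $D\{x\}$ agreeing with $\hat y$ to any prescribed order.*

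Unknowns that enter polynomially may have constant terms, since these can be subtracted.

**Lemma 4.** *Let $c_j=\Psi_j(t,b)$ for $j\ge0$, where the $\Psi_j$ are convergent and $b$ is a tuple in $tK$. There is an $r$ with the following property. For every admissible $D$ containing $c_0,\dots,c_r$, some tuple $\tilde b$ in $tD$ satisfies $c_j=\Psi_j(t,\tilde b)$ for all $j$. In particular,*
$$K\{x\}\cap D[[x]]=D\{x\}.$$

*Proof.* The ideal generated by all $\Psi_j(t,y)-\Psi_j(t,\tilde y)$ in $\mathbb C\{t,y,\tilde y\}$ is generated by those with $j\le r$, for some $r$. Apply the approximation theorem to the equations $\Psi_j(t,\tilde b)=c_j$, $j\le r$. For the last assertion, let the $\Psi_j$ be the coefficients in $x$ of one convergent series $\Psi(x,t,y)$. ∎

### 3.2. Solutions of singular differential equations

Fix $1\le m\le\infty$ and put $\delta=t^m\,d/dt$. Call a tuple $b$ in $tK$ *stable* if $\delta\langle b\rangle\subset\langle b\rangle$. Equivalently, $b$ is a formal solution of a system
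$$t^m\frac{dy}{dt}=f(t,y),\qquad f\text{ convergent}. \tag{8}$$
Let $D_m$ be the union of the algebras $\langle b\rangle$ over all stable $b$. In particular $D_\infty=K$.

Concatenations and complex conjugates of stable tuples are stable. So are their tails, by (7) and the identity
$$\delta b^{[1]}=(\delta b)/t-t^{m-1}(b/t).$$
Hence $D_m$ is admissible.

**Lemma 5.** *For $m<\infty$ and $a\in K$, the following are equivalent:*

1. $a\in D_m$;
2. $a(t+t^ms)\in D_m\{s\}$;
3. $a(t+t^ms)\in K\{s\}$.

*Proof.* (1)⇒(2). Let $Y(s,t,y)$ be the convergent solution of the regular initial value problem
$$\partial_sY=(1+t^{m-1}s)^{-m}f(t+t^ms,Y),\qquad Y|_{s=0}=y.$$
By uniqueness, a solution $b$ of (8) satisfies
$$b(t+t^ms)=Y(s,t,b(t)). \tag{9}$$
This gives (2). The implication (2)⇒(3) is trivial.

(3)⇒(1). Expanding in $s$ shows that all $t^{mj}a^{(j)}$ lie in a single algebra $\langle b\rangle$. So do all $c_j=\delta^ja$, since they are combinations of these with polynomial coefficients.

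Take $r$ from Lemma 4 and put $c=(c_0,\dots,c_r)$. Apply that lemma with $D=\bigcup_\nu\langle c^{[\nu]}\rangle$. We obtain one $\nu\geq1$ and convergent series $\Phi_j$ such that
$$c_j=\Phi_j(t,c^{[\nu]})\quad\text{for all }j .$$

Modulo $t^\nu$, the gradients $\nabla_y\Phi_j(t,c^{[\nu]})$ lie in a finite-dimensional complex vector space. So there are $R\ge r$ and constants $\kappa_j$ such that $\Gamma=\Phi_{R+1}-\sum_{j\le R}\kappa_j\Phi_j$ satisfies
$$\nabla_y\Gamma(t,c^{[\nu]})\equiv0\pmod{t^\nu}.$$
Write $c^{[\nu]}=P+t^\nu c^{[2\nu]}$. Then also $\nabla_y\Gamma(t,P)\equiv0\pmod{t^\nu}$. Taylor's formula gives
$$\Gamma(t,P+t^\nu y)=\Gamma(t,P)+t^{2\nu}g(t,y)$$
with $g$ convergent.

Put $\xi_j=c_j^{[2\nu]}$ and $\xi=(\xi_0,\dots,\xi_R)$. Substituting $y=c^{[2\nu]}$ shows that
$$t^{2\nu}\Big(\xi_{R+1}-\sum_{j\le R}\kappa_j\xi_j-g(t,\xi_0,\dots,\xi_r)\Big)$$
converges. Hence $\xi_{R+1}\in\langle\xi\rangle$.

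Finally, $\delta c_j=c_{j+1}$ implies that $\delta\xi_j+2\nu t^{m-1}\xi_j-\xi_{j+1}$ is a polynomial. So $\xi$ is stable, and $a=c_0\in\langle\xi\rangle\subset D_m$. ∎

The next lemma is a form of Néron's desingularization argument.

**Lemma 6.** *Every finite subset of $D_m$ lies in $\langle b\rangle$ for some real stable tuple $b$ that satisfies no nonzero convergent relation $g(t,b)=0$.*

*Proof.* Taking real and imaginary parts gives a real stable tuple whose algebra contains the subset. Choose a shortest such tuple $b$, and suppose $g(t,b)=0$ with $g\neq0$. We may assume $g$ is real.

Some $y$-derivative of $g$ is nonzero along $b$. Replacing $g$ by a suitable derivative, we may assume that $g(t,b)=0$ and that $\nabla_yg(t,b)$ has finite order $e$. Take $\nu>e$ and write $b=P+t^\nu b^{[\nu]}$. Then
$$g(t,P+t^\nu y)=g(t,P)+t^\nu\nabla_yg(t,P)\cdot y+t^{2\nu}O(y^2).$$
Substituting $y=b^{[\nu]}$ gives $g(t,P)=O(t^{\nu+e+1})$.

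Division by $t^{\nu+e}$ therefore gives a convergent relation for $b^{[\nu]}$ with nonzero $y$-gradient at the origin. By the implicit function theorem, one component of $b^{[\nu]}$ can be dropped without changing $\langle b^{[\nu]}\rangle\supset\langle b\rangle$. This contradicts the choice of $b$. ∎

**Lemma 7.** *Let $m<\infty$, let $f$ be real, and let $b$ be a real formal solution of (8) with $b(0)=0$. Then $b$ is the Taylor series of a real Gevrey solution $\lambda$ defined near $0\in\mathbb R$. If $m=1$, then $b$ converges.*

*Proof.* The case $m=1$ is the classical convergence theorem for Briot–Bouquet systems. Let $m\geq2$. We use two known results.

- Each half-branch of a real formal invariant curve of a vector field, if the curve is not contained in the singular locus, has a trajectory asymptotic to it [LS, Theorem 2]. Apply this to $t^m\partial_t+f\cdot\partial_y$. We get a real solution $\lambda$ asymptotic to $b$ on both sides of $0$. By (8), its derivatives have the corresponding asymptotic expansions, so $\lambda$ is smooth.
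- Formal solutions of (8) are multisummable [Br]. In particular, there is a holomorphic solution $y_+$, not necessarily real, with Gevrey asymptotic expansion $b$ on a sector containing $(0,\varepsilon)$. It is a Gevrey function on $[0,\varepsilon)$, after shrinking $\varepsilon$.

It suffices to show that the flat function $\Delta=\lambda-y_+$ is Gevrey for $t\ge0$. The argument for $t\le0$ is the same. The function $\Delta$ solves a linear system $t^m\,d\Delta/dt=B(t)\Delta$ with $B$ smooth up to $0$. We may assume that $\Delta$ vanishes nowhere for $t>0$.

*Exponential decay.* Apply the formal Hukuhara–Turrittin reduction [W], and truncate the gauge transformation at high order. After a substitution $t=x^r$ and a meromorphic change of unknown, we get a flat solution $v$ of
$$x\,v'=\big(\operatorname{diag}\mu_j(1/x)+O(1)\big)v,$$
where the $\mu_j$ are polynomials without constant term. For small $x>0$, each $\operatorname{Re}\mu_j(1/x)$ is either at least $c/x$, with $c>0$, or at most $0$. Let $P$ and $R$ be the sums of $|v_j|^2$ over these two groups of indices. Then
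$$xP'\ge 2cP/x-C(P+R),\qquad xR'\le C(P+R).$$

For small $x$ we have $(P-R)'>0$ wherever $P=R$. So if $R>P$ at some small $x_0$, then $R>P$ on $(0,x_0]$. This gives $R(x)\ge R(x_0)(x/x_0)^{2C}$, contradicting flatness. Hence $R\le P$ and $xP'\ge cP/x$ near $0$. Integrating, we obtain $|\Delta(t)|\le Ce^{-c_1t^{-1/r}}$ with $c_1>0$.

*Derivatives.* Identity (9) also holds for the actual solutions $\lambda$ and $y_+$. Thus $s\mapsto\Delta(t+t^ms)$ extends holomorphically to a fixed disc, where it is bounded by $C|\Delta(t)|$. Cauchy's inequalities give
$$|\Delta^{(j)}(t)|\le C^{j+1}j!\,t^{-mj}e^{-c_1t^{-1/r}}\le C_1^{j+1}j!^{\,1+mr}. \qquad ∎$$

## 4. Proof of Theorem B

Let $\mathcal M\subset\mathbb C^N\times\mathbb C^N$ be the complexification of $M$, with the complexified coordinates $(p,t)$ of (1). Its two projections $\pi,\bar\pi$ to $\mathbb C^N$ are submersions. The $\bar L_j$ span the tangent spaces to the fibres of $\pi$, and the $L_j$ do so for $\bar\pi$.

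Choose normal coordinates for $M^*$, and split vectors as $X=(X',X'')\in\mathbb C^n\times\mathbb C^k$. The ideal of the complexification $\mathcal M^*$ is generated by either of the systems
$$X''=Q(X',U),\qquad U''=\bar Q(U',X).$$
The formal map $(H\circ\pi,\bar H\circ\bar\pi)$ takes values in $\mathcal M^*$. Put
$$Q_\beta=\partial_{X'}^\beta Q,\qquad g_\beta=\bar Q_\beta(0,H),\qquad \bar g_\beta=Q_\beta(0,\bar H).$$

There is an integer $\kappa$ with the following property. In it, $I$ is any ideal of a formal power series ring, and all arguments have zero constant term.

**(S)** *If $Q_\beta(S',U)\equiv Q_\beta(S',\tilde U)\pmod I$ for $|\beta|\le\kappa$ and one $S'$, then this holds for all $\beta$ and all $S'$. The same is true for $\bar Q$.*

Indeed, Noetherianity of $\mathbb C\{S',U,\tilde U\}$ gives the congruences for all $\beta$. Taylor expansion in the first argument, together with the closedness of $I$, then gives them for all $S'$.

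The main task is to prove that $g_\beta\circ\pi$ has components in $D_m\{p\}$. Below, membership of a vector in a ring is meant componentwise.

### Step 1. Reflection

Let $v(t,y)$ be a convergent map into $\mathcal M$ with $v(0)=0$. Call a formal function $\varphi$ on $\mathcal M$ *tame along $v$* if $(\partial^\alpha\varphi)\circ v\in K\{y\}$ for all $\alpha$. Put $\mathcal A=K\{y\}$. With new variables $\epsilon\in\mathbb C^{2n+k}$, tameness says that $\varphi(v+\epsilon)\in\mathcal A[[\epsilon]]$.

**Lemma 8.** *All $g_\beta\circ\pi$ are tame along $v$ if and only if all $\bar g_\beta\circ\bar\pi$ are.*

*Proof.* By symmetry it suffices to prove one direction. Assume the $g_\beta\circ\pi$ are tame. Put
$$X=H(\pi(v+\epsilon)),\qquad U=\bar H(\bar\pi(v+\epsilon)),$$
and fix $\nu>\kappa+1$.

For an unknown polynomial $S$ in $\epsilon$ of degree less than $\nu$, consider
$$\bar Q_\beta(0,S)\equiv\bar Q_\beta(0,X)\pmod{(\epsilon)^\nu},\qquad|\beta|\le\kappa .$$
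By tameness, these are finitely many equations over $\mathcal A$ for the coefficients of $S$. The truncation of $X$ is a formal solution. Approximation gives a solution $S\in\mathcal A[\epsilon]$ with the same $1$-jet at the origin as $X$.

Since $U''=\bar Q(U',X)$, property (S) gives $U''\equiv\bar Q(U',S)$. Hence
$$S''\equiv Q(S',U)\pmod{(\epsilon)^\nu}. \tag{10}$$

Let $L_j$ act in the variables $\epsilon$, with its coefficients evaluated at $v+\epsilon$. These operators preserve $\mathcal A[[\epsilon]]$ and annihilate $U$. The matrix $(L_jS'_i)$ is invertible, because $dH(0)$ maps $T_0^{1,0}M$ onto $T_0^{1,0}M^*$. So suitable combinations $\Lambda_j$ of the $L_j$, with coefficients in $\mathcal A[[\epsilon]]$, satisfy $\Lambda_jS'_i=\delta_{ij}$. Applying them to (10) gives
$$Q_\beta(S',U)\equiv\Lambda^\beta S''\pmod{(\epsilon)^{\nu-\kappa}},\qquad|\beta|\le\kappa .$$

The right sides lie in $\mathcal A[[\epsilon]]$. A second approximation gives $T\in\mathcal A[\epsilon]$ satisfying these congruences in place of $U$. By (S), for every $\beta$,
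$$Q_\beta(0,U)\equiv Q_\beta(0,T)\pmod{(\epsilon)^{\nu-\kappa}},$$
and $Q_\beta(0,T)\in\mathcal A[[\epsilon]]$. Since $\nu$ is arbitrary, $\bar g_\beta\circ\bar\pi$ is tame. ∎

Call $v$ *good* if the equivalent conditions of Lemma 8 hold. The curve $v(t)=(0,t)$ is good, because in this case there are no variables $y$ and $\mathcal A=K$.

Tameness of $g_\beta\circ\pi$ along $v$ depends only on $\pi\circ v$, and flows of the $\bar L_j$ do not change $\pi$. The same holds for $\bar\pi$ and the $L_j$. By induction, every map
$$v(t,y)=\exp(y_rY_r)\circ\dots\circ\exp(y_1Y_1)(0,t),\qquad Y_i\in\{L_j,\bar L_j\}, \tag{11}$$
is good.

### Step 2. The functions $g_\beta\circ\pi$ lie in $D_m\{p\}$

Suppose $m<\infty$, and put $\Pi(p,s,t)=(p,t+t^ms)$. A field $Y=\sum a_i\partial_{p_i}+a\,t^m\partial_t$ in $\mathfrak g$ has a unique $\Pi$-related lift with no $\partial_t$-component:
$$\tilde Y=\sum(a_i\circ\Pi)\,\partial_{p_i}+(a\circ\Pi)(1+t^{m-1}s)^m\,\partial_s .$$
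By uniqueness, lifting respects brackets. By (1), the lifts of the $L_j,\bar L_j$ and their brackets span the $(p,s)$-space at $0$.

Let $r$ be the dimension of that space. There is a composition
$$\Phi_y=\exp(y_r\tilde Y_r)\circ\dots\circ\exp(y_1\tilde Y_1),\qquad Y_i\in\{L_j,\bar L_j\},$$
such that $y\mapsto\Phi_y(0)$ has generic rank $r$. This is the usual proof of Chow's theorem. As long as the rank is below $r$, the lifted fields cannot all be tangent to the image, so one more flow raises the generic rank.

We now go out and return, as in the Segre set technique of Baouendi, Ebenfelt and Rothschild. Put
$$\Xi(y,\eta,t)=\Phi_y^{-1}\circ\Phi_{y+\eta}(0,0,t).$$
The map $\Pi\circ\Xi$ comes from a map of the form (11) by a linear substitution of the times. So for $\varphi=g_\beta\circ\pi$ we have
$$\varphi\circ\Pi\circ\Xi=\Psi(y,\eta,t,b(t)),$$
with $\Psi$ convergent and $b$ a tuple in $tK$.

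Since $\Xi(y,0,0)=0$, both sides are power series in $(\eta,t)$ whose coefficients are holomorphic in $y$ on one fixed ball. We may therefore fix a small $y=y^0$ at which the rank is $r$. The map $(\eta,t)\mapsto\Xi(y^0,\eta,t)$ is a biholomorphic germ that fixes $0$ and preserves $t$. Composing with its inverse gives
$$\varphi(p,t+t^ms)\in K\{p,s\}.$$

Setting $s=0$ gives $\varphi\in K\{p\}$. By Lemma 5, each coefficient of $\varphi$ as a series in $p$ lies in $D_m$. By Lemma 4,
$$g_\beta\circ\pi\in D_m\{p\}. \tag{12}$$

For $m=\infty$, omit $s$ and take $\Pi=\mathrm{id}$. The same argument gives $\varphi\in K\{p\}$, which is (12).

### Step 3. Replacing $H$

Choose a holomorphic section $\iota$ of $\pi$ through $0$, and put $w=t\circ\iota$. A point $\xi\in\mathcal M$ is joined to $\iota(\pi(\xi))$ by flows of the $\bar L_j$, with times that are holomorphic in $\xi$ and vanish at $0$. Lifting these flows as in Step 2 shows that
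$$w\circ\pi=t+t^m\sigma(p,t),\qquad\sigma\text{ convergent},\quad\sigma(0)=0. \tag{13}$$
In particular $dw(0)\ne0$. Complete $w$ to coordinates $(x,w)$ on $\mathbb C^N$.

Composing (12) with $\iota$ gives $g_\beta\in D_m\{x\}$, with $w$ in the role of $t$. By approximation there is $\tilde H\in D_m\{x\}$, agreeing with $H$ up to order $\ell$, such that
$$\bar Q_\beta(0,\tilde H)=g_\beta\qquad\text{for }|\beta|\le\kappa.$$
By (S) this holds for all $\beta$. Also by (S), we can replace first $H$ by $\tilde H$, and then $\bar H$ by the conjugate of $\tilde H$, in the map $(H\circ\pi,\bar H\circ\bar\pi)$ without leaving $\mathcal M^*$. So $\tilde H$ is a formal equivalence. By (13) and Lemma 5,
$$\tilde H\circ\pi\in D_m\{p\}. \tag{14}$$

Suppose $M^*$ is holomorphically nondegenerate. Then some $N$ components of the maps $\bar Q_\beta(0,\cdot)$ form a map $\Theta$ with $\det D\Theta\not\equiv0$ [BER, Chapter XI]. We have
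$$0=\Theta(\tilde H)-\Theta(H)=B\,(\tilde H-H),$$
where the matrix $B$ agrees with $D\Theta(H)$ up to order $\ell$. For large $\ell$ we get $\det B\ne0$. So in this case $\tilde H=H$.

### Step 4. Realization

By (14) and Lemma 6,
$$\tilde H\circ\pi=\Psi(p,t,b(t)),$$
where $\Psi$ is convergent and $b$ is real, stable, and satisfies no nonzero convergent relation. The tuple $b$ solves a system (8), in which we may take $f$ real. For $m=\infty$ take $f=0$.

Let $\rho^*$ be a defining function of $M^*$, and write $\bar L_j=\sum_ia_{ji}\partial_{p_i}+a_jt^m\partial_t$. Consider the following convergent series in $(p,t,y)$:
$$\rho^*(\Psi,\bar\Psi),\qquad \sum_ia_{ji}\Psi_{p_i}+a_j\,(t^m\Psi_t+\Psi_yf).$$
They vanish on $y=b(t)$, because $\tilde H$ is a formal holomorphic map sending $M$ into $M^*$. Each of their coefficients in $p$ is thus a convergent relation for $b$. Hence they vanish identically.

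It follows that for *every* real smooth solution $\lambda$ of (8) with $\lambda(0)=0$, the map
$$h(p,t)=\Psi(p,t,\lambda(t))$$
is a CR map from $M$ to $M^*$.

If $m<\infty$, take $\lambda$ from Lemma 7. Then $h$ is Gevrey with Taylor series $\tilde H$, and it is analytic when $m=1$. If $m=\infty$, equation (8) is vacuous, and we take for $\lambda$ the Taylor polynomial of $b$ of degree $\ell$. Then $h$ is analytic.

In all cases $h$ agrees with $H$ up to order $\ell\geq 1$, so it is a diffeomorphism. An analytic CR diffeomorphism of generic submanifolds extends biholomorphically. Together with the last paragraph of Step 3, this proves Theorem B. ∎

**Proof of Corollary C.** A hypersurface has $d\le1$. Use [BMR] when $d=0$ and Theorem B when $d=1$. A holomorphically nondegenerate hypersurface is not Levi-flat, so in that case $m<\infty$. This proves everything except the algebraic assertion.

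For that we use Mir's deduction from [KLS]. A smooth CR diffeomorphism between holomorphically nondegenerate real-algebraic hypersurfaces extends holomorphically [BHR]. The given formal equivalence is the Taylor series of such a diffeomorphism, so it converges. ∎
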